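# Connectedness of closed affine Deligne–Lusztig varieties via Smith theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the connected components of the closed affine Deligne–Lusztig variety $X_{\le w}(b)$ when $b$ is Hodge–Newton irreducible with respect to the generic Newton point of $w$. Here $w$ is any element of the Iwahori–Weyl group of any reductive group over any non-archimedean local field. The same argument proves the conjecture on $\pi_0(X(\mu,b)_K)$ in all characteristics. For a large class of groups we also show that the components have no higher mod $p$ cohomology.

## 0. Introduction

Let $F$ be a non-archimedean local field of any characteristic, with residue characteristic $p$. Let $\breve F$ be the completed maximal unramified extension, $k$ its residue field, and $\sigma$ the Frobenius. Let $G$ be a connected reductive $F$-group and $I\subset G(\breve F)$ a $\sigma$-stable Iwahori subgroup. The Iwahori–Weyl group is $\tilde W=W\rtimes\Omega$, where $W$ is the affine Weyl group and $\Omega\cong\pi_1(G)_{\Gamma_0}$ is the group of inertia coinvariants. Let $\eta:G(\breve F)\to\Omega$ be the Kottwitz homomorphism. For $b\in G(\breve F)$, let $\kappa(b)$ be the class of $\eta(b)$ in $\Omega_\sigma$, and let $\nu_b$ be the dominant Newton point.

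For $w\in\tilde W$, a geometric conjugacy class of cocharacters $\mu$, and a $\sigma$-stable parahoric $P_K\supset I$, put
$$X_{\le w}(b)=\{gI: g^{-1}b\sigma(g)\in\overline{IwI}\},\qquad X(\mu,b)_K=\{gP_K: g^{-1}b\sigma(g)\in P_K\mathrm{Adm}(\mu)P_K\}.$$
Let $\tau\in\Omega$ be the image of $w$, respectively of $\mathrm{Adm}(\mu)$. Then $\eta$ maps the variety to
$$\Omega(b,\tau)=\{\omega\in\Omega:\omega^{-1}\eta(b)\sigma(\omega)=\tau\},$$
which is a coset of $\pi_1(G)_{\Gamma_0}^\sigma$ when $\kappa(b)=\kappa(\tau)$.

Write $\nu'\gg\nu$ if $\nu'-\nu$ is a combination of the simple coroots with all coefficients strictly positive. Let $\mu^\diamond$ be the Galois average of $\mu$. Let $b_w$ represent the generic class of $IwI$, that is, the largest $\sigma$-conjugacy class meeting $\overline{IwI}$.

### Previous results

The pair $(\mu,b)$ is *Hodge–Newton irreducible* if $\kappa(b)=\kappa(\tau)$ and $\mu^\diamond\gg\nu_b$. A conjecture recorded by He and by Zhou says that then $\pi_0(X(\mu,b)_K)\cong\Omega(b,\tau)$. It has been proved:

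- at hyperspecial level, by Viehmann, Chen–Kisin–Viehmann and Nie [Vi, CKV, N1];
- for basic $b$, by He–Zhou [HZ];
- for split groups by Chen–Nie [CN], and for all unramified groups by Nie [N2];
- for all groups over $p$-adic fields, by Gleason–Lim–Xu [GLX], using $p$-adic Hodge theory.

To my knowledge, the conjecture was open for general groups in equal characteristic. I also know of no determination of $\pi_0(X_{\le w}(b))$ for general $w$ and non-basic $b$, in either characteristic, even for $\mathrm{GL}_n$.

### New results

**Theorem A.** *Let $F$, $G$ and $w\in\tilde W$ be arbitrary, and suppose $\kappa(b)=\kappa(w)$.*

1. *If $\nu_{b_w}\gg\nu_b$, then $\eta$ induces a bijection $\pi_0(X_{\le w}(b))\to\Omega(b,\tau)$.*
2. *Suppose $G_{\rm ad}$ is $F$-simple, $b_w$ is not basic, and $\nu_{b_w}\gg\nu_b$ fails. Then every nonempty fibre of $\eta$ on $X_{\le w}(b)$ has infinitely many connected components.*

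**Theorem B.** *Let $F$, $G$ and $K$ be arbitrary. If $(\mu,b)$ is Hodge–Newton irreducible, then $\eta$ induces a bijection $\pi_0(X(\mu,b)_K)\to\Omega(b,\tau)$.*

Let $\Sigma$ be the reduced root system attached to $W$. Let $\sigma_0$ be the automorphism of its finite Dynkin diagram induced by $\sigma$. Consider the condition:

$(*)$ For each connected component of this diagram, its stabilizer in $\langle\sigma_0\rangle$ acts on it through a group of order $1$ or $p$.

This holds, for example, for all inner forms of split groups and their Weil restrictions.

**Theorem C.** *Assume $(*)$. In Theorems A(1) and B, every connected component $Z$ satisfies $H^i_{\text{ét}}(Z,\mathbb F_p)=0$ for all $i>0$.*

I do not know whether $(*)$ can be removed from Theorem C.

### Method

Our variety is the fixed locus of a cyclic group of order $n$ acting on a larger variety $Y_n$. The latter has the mod $p$ cohomology of an affine Deligne–Lusztig variety for $(b\sigma)^n$. For suitable large $n$, Hodge–Newton irreducibility forces that variety to contain every stratum that contributes to mod $p$ cohomology. It is therefore acyclic, like the whole flag variety. If $n$ is a power of $p$, Smith theory passes acyclicity to the fixed locus. Finally, connectedness depends only on the Coxeter data, so we may change $p$ to arrange $(*)$.

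The use of Smith theory is inspired by its role in cyclic base change [TV, Fe]. The reduction steps are those of Deligne–Lusztig and He [He1]. Wang [Wa] used such steps for the mod $p$ cohomology of classical Deligne–Lusztig varieties. None of the connectedness theorems listed above is used.

Throughout, "connected" includes "nonempty".

## 1. Combinatorics

Let $(W,S)$ act on the reduced apartment $V$, with base alcove $\mathbf a$ of barycentre $v$. Take a special vertex of $\mathbf a$ as origin. Then $W=Q^\vee\rtimes W_0$, and the walls are $\{\alpha=n\}$ for $\alpha\in\Sigma$, $n\in\mathbb Z$. Choose positive roots so that $\mathbf a$ is dominant. We use the usual notation $\rho$, $\rho^\vee$, $w_0$, and write $t^\xi$ for translation by $\xi$. The dominant conjugate of $\xi$ is $\xi^+$, and $\le$ on $V$ is the real dominance order. The symbol $O(1)$ denotes a bounded number or vector.

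The group $\hat W=W\rtimes\mathrm{Aut}(W,S)$ acts on $V$ by affine isometries and carries a length function and a Bruhat order. The linear part $\bar x$ of $x\in\hat W$ lies in $W_0\,\epsilon(x)$ for a unique diagram automorphism $\epsilon(x)$ of $\Sigma$. Define $\nu(x)$ by $x^N=t^{N\nu(x)}$ for sufficiently divisible $N$. The element $x$ is *straight* if $\ell(x^n)=n\ell(x)$ for all $n\ge1$, or equivalently $\ell(x)=\langle2\rho,\nu(x)^+\rangle$.

An *ideal* is a finite, downward closed subset of a single $W$-coset in $\hat W$. The *principal* ideals are $[x]=\{y:y\le x\}$. We have $[x][y]=[x*y]$, where $*$ is the Demazure product. Hence products of ideals are ideals.

Put $\lambda(x)=(xv-v)^+$. Then
$$x\le y\Rightarrow\lambda(x)\le\lambda(y),\qquad \lambda(xy)\le\lambda(x)+\epsilon(x)\lambda(y),\qquad \ell(x)=\langle2\rho,\lambda(x)\rangle+O(1).\tag{1}$$
For the first assertion, let $x=ry<y$ with $r$ a reflection. Its wall separates $v$ from $yv$, so $xv-v$ lies on the segment from $yv-v$ to $\bar r(yv-v)$. The second follows from $(\xi+\xi')^+\le\xi^++\xi'^+$, and the third from counting walls. Also $\lambda(axa')=\epsilon(a)\lambda(x)+O(1)$ for $a,a'$ in a fixed finite set.

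For a dominant coweight $\xi$, let $m_\xi$ be the least element of $W_0t^\xi W_0$. It is standard that $m_\xi\le m_{\xi'}$ if and only if $\xi'-\xi$ is a sum of positive coroots. For regular $\xi$ we have $m_\xi=t^\xi w_0$, of length $\langle 2\rho,\xi\rangle-\ell(w_0)$.

For regular $\xi\in V$, call a wall crossing *$\xi$-positive* if it crosses the wall in the same direction as $\xi$ does. A gallery with only $\xi$-positive crossings is minimal. Every minimal gallery is $\xi$-positive for some $\xi$: perturb the vector joining the barycentres of its ends.

**Lemma 1.1.** *There is a constant $R$, depending only on $(W,S)$, such that:*

(a) *if $Wx=Wy$ and $\lambda(x)+R\rho^\vee\le\lambda(y)$, then $x\le y$;*

(b) *$\ell(x*y)\ge\ell(x)+\ell(y)-R$ for all $x,y$.*

Part (b) is a weak form of Lusztig's bound [Lu, §7].

*Proof.* In both parts we may assume $x,y\in W$.

(a) Fix a regular dominant $\zeta\in Q^\vee$ with $t^\zeta\ge w_0$. A large multiple of any regular dominant element will do. Let $x\in W_0t^\xi W_0$ and $y\in W_0t^{\xi'}W_0$ with $\xi,\xi'$ dominant. Then $\xi=\lambda(x)+O(1)$ and $\xi'=\lambda(y)+O(1)$. For large $R$ we get $\xi'\ge\xi+3\zeta$, so
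$$y\ge m_{\xi+3\zeta}=t^\zeta\cdot t^\xi\cdot t^\zeta\cdot m_\zeta .$$
Lengths add in this product, so it dominates every element of $W_0t^\xi W_0$.

(b) Choose $\xi,\zeta$ so that the minimal galleries from $\mathbf a$ to $x\mathbf a$ and to $y\mathbf a$ are $\xi$-positive and $\zeta$-positive respectively. Let $y=s_1\cdots s_l$ be reduced, and put $z_0=x$. Put $z_i=z_{i-1}s_i$ if this crossing is $\xi$-positive, and $z_i=z_{i-1}$ otherwise.

Write $z_i=g_is_1\cdots s_i$. In the first case $g_i=g_{i-1}$. In the second, $g_i=rg_{i-1}$, where $r$ is the reflection in the wall not crossed. The omitted crossing is $\bar g_{i-1}\zeta$-positive but not $\xi$-positive, so $(\xi,\bar g_i\zeta)>(\xi,\bar g_{i-1}\zeta)$. Thus the second case occurs fewer than $|W_0|$ times. The resulting gallery from $\mathbf a$ to $z_l\mathbf a$ is $\xi$-positive, hence minimal, and $z_l\le x*y$. ∎

### Rotations and slopes

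If $s\in S$ and $x=sx'>x'$, we say that $x$ and $x'*s$ are *related by a rotation*. We regard this relation as symmetric. Note that $[x]=[s][x']$ and $[x'*s]=[x'][s]$.

Call $x=ux_0$ *terminal* if $x_0$ is straight and there is $K\subset S$ such that:

- $W_K$ is finite, $x_0Kx_0^{-1}=K$, and $x_0$ is minimal in $W_Kx_0$;
- $u\in W_K$, and $u\notin W_{K'}$ for every proper $x_0$-stable subset $K'\subset K$.

He and Nie proved that every element can be moved to a terminal one by steps $x\mapsto sxs$ that do not increase length ([HN]; see [He1, Theorem 2.3]). The last condition on $u$ is obtained by shrinking $K$.

A nontrivial length-preserving step has $sx<x$ or $xs<x$, so it is a rotation. If $\ell(sxs)<\ell(x)$, a rotation relates $x$ to the shorter element $sx$. Induction on length gives:

**Lemma 1.2.** *Every $x$ is linked by rotations to a terminal element of length at most $\ell(x)$.*

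An ideal $C\subset W\delta$, with $\delta\in\mathrm{Aut}(W,S)$, has *slope* $\nu_C$ if $\nu_C$ is dominant and $\epsilon(\delta)$-invariant and, with bounds independent of $n\ge1$,

- $\lambda(y)\le n\nu_C+O(1)$ for all $y\in C^n$;
- $\lambda(y_n)=n\nu_C+O(1)$ for some $y_n\in C^n$.

Here $C^n$ is the $n$-fold product in $\hat W$. A slope is unique if it exists.

**Lemma 1.3.**

(a) *Every $[x]$ has a slope. It is invariant under rotations, and equals $\nu(x_0)^+$ if $x=ux_0$ is terminal.*

(b) *If $\epsilon(x)=1$, then $\lambda(x)=\nu_{[x]}+O(1)$, with a bound depending only on $(W,S)$.*

(c) *If $ux_0$ is terminal, $x'\le ux_0$ and $x'\notin W_Kx_0$, then $\langle2\rho,\nu_{[x']}\rangle<\ell(x_0)$.*

*Proof.* Let $w_K$ be the longest element of $W_K$.

(a) For terminal $x$ we have $W_K[x_0]=[w_Kx_0]=[x_0]W_K$. Hence $x_0^n\in[x]^n\subset W_K[x_0^n]$, and (1) gives the slope. The identities $(AB)^{n+1}=A(BA)^nB$ and $(BA)^{n+1}=B(AB)^nA$ show that rotations preserve the existence and the value of a slope. Apply Lemma 1.2.

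(b) By (1), $\nu_{[x]}\le\lambda(x)$. By Lemma 1.1(b), the $n$-th Demazure power of $x$ has length at least $n(\ell(x)-R)$. Hence $\ell(x)-R\le\langle2\rho,\nu_{[x]}\rangle$. So $\lambda(x)-\nu_{[x]}$ is a nonnegative combination of simple coroots whose pairing with $2\rho$ is bounded.

(c) Put $m=w_K*x'*w_K$, so that $m<w_Kx_0$. Write $m=m_1w_K$ with lengths adding. Then $\ell(m_1)<\ell(x_0)$ and $m*m=m_1*m$. Thus elements of $[x']^n$ have length at most $n\ell(m_1)+\ell(w_K)$. ∎

### Gated ideals

Call an ideal $C$ *gated* if $xC$ has a least element for every $x\in\hat W$. For a dominant coweight $\mu$, put $\mathrm{Adm}(\mu)=\bigcup_{u\in W_0}[t^{u\mu}]$.

**Lemma 1.4.**

(a) *Products of gated ideals are gated. Principal ideals are gated.*

(b) *If $W=W'\times W''$ as Coxeter groups, every gated ideal in $W$ is a product of gated ideals of $W'$ and $W''$.*

(c) *Let $\delta\in\mathrm{Aut}(W,S)$, and let $K\subset S$ be $\delta$-stable with $W_K$ finite. Then $W_K\mathrm{Adm}(\mu)W_K\delta$ is gated, and its slope is the $\epsilon(\delta)$-average of $\mu$.*

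*Proof.* If $x\le x'$ and $s\in S$, then $\min(x,xs)\le\min(x',x's)$. By induction on $\ell(y)$,
$$x\le x'\ \Longrightarrow\ \text{for each } y \text{ there is } y'\le y \text{ with } xy'\le x'y.\tag{2}$$

(a) By (2), if a set $B$ has least element $m$ and $C$ is gated, then $\min(mC)$ is least in $BC$. The ideals $[s]$ and the length-zero singletons are gated, so (a) follows. In particular $B[y]$ has a least element. By symmetry, so does $[y]B$.

(b) Suppose $(x',1),(1,x'')\in C$, and put $x=(x',x'')$. Then $x^{-1}C$ meets both $W'$ and $W''$, so its least element is $1$. Hence $x\in C$. Thus $C$ is a product, and its factors are clearly gated.

(c) Put $A=\mathrm{Adm}(\mu)$. For $\xi\in W_0\mu$, the element $s*t^\xi$ is either $t^\xi$ or $t^{\bar s\xi}s$. So $[s]A\subset A[s]$, and symmetrically $A[s]\subset[s]A$. This gives the familiar centrality of $A$ (compare [Ha]):
$$[y]A=A[y]\qquad(y\in W).\tag{3}$$

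Let $\xi\in Q^\vee$ be sufficiently dominant. Every element of $A$ lies in some $t^\chi W_0$ with $\mu-\chi$ a sum of positive coroots. Its product with $m_\xi=t^\xi w_0$ lies in $t^{\xi+w_0\chi}W_0$, and so dominates $m_{\xi+w_0\mu}=m_\xi t^\mu$. Thus $m_\xi A$ has a least element.

Now let $x$ be arbitrary. Multiplying on the left by a length-zero element, we may assume $x\in W$. Choose $u\in W_0$ so that a minimal gallery from $u\mathbf a$ to $ux\mathbf a$ is $\rho^\vee$-positive. For sufficiently dominant $\zeta\in Q^\vee$, it extends to a $\rho^\vee$-positive gallery from $t^{-\zeta}\mathbf a$ to $t^\zeta w_0\mathbf a$. Hence $m_{2\zeta}=axa'$ with lengths adding.

The set $B=[a^{-1}]m_{2\zeta}[a'^{-1}]$ has a least element. It contains $x$ and nothing shorter, so $\min B=x$. By (3), $BA=[a^{-1}](m_{2\zeta}A)[a'^{-1}]$ also has a least element. By (2), that element lies in $xA$. So $A$ is gated, and by (a) so is $W_KAW_K\delta$.

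Finally, (3) gives $(W_KAW_K\delta)^n=W_K(A\delta)^n$. Put $\mu_n=\sum_{i=0}^{n-1}\epsilon(\delta)^i\mu$. By (1), $\lambda\le\mu_n$ on $(A\delta)^n$. Since $\delta A\delta^{-1}=\mathrm{Adm}(\epsilon(\delta)\mu)$, we also have $t^{\mu_n}\delta^n\in(A\delta)^n$. This gives the slope. ∎

## 2. Mod $p$ cohomology

A *space* is an increasing union, along closed immersions, of a sequence of perfections $Z$ of projective $k$-schemes. For a closed subspace $X'\subset X$, put
$$H^i(X,X')=\varprojlim_Z H^i_{\text{ét}}(Z,j_!\mathbb F_p),\qquad j:Z\setminus X'\hookrightarrow Z,$$
and $H^i(X)=H^i(X,\emptyset)$. Call $X$ *acyclic* if $H^0(X)=\mathbb F_p$ and $H^i(X)=0$ for $i>0$. Acyclic spaces are connected. By the Artin–Schreier sequence, **$\mathbb P^1$ is acyclic.**

The groups in the limit are finite and vanish for $i>2\dim Z$. In particular the limits are exact. So we have long exact sequences of pairs and triples, Mayer–Vietoris sequences for closed covers, and excision $H^*(X_1\cup X_2,X_2)=H^*(X_1,X_1\cap X_2)$. Products of acyclic spaces are acyclic.

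If $X$ is a scheme locally perfectly of finite type, the $Z$ can be interlaced with quasi-compact open subsets. Then $H^i(X)$ is the usual étale cohomology.

Let $f:Y\to X$ be proper. Proper base change and constructibility of direct images hold for $\mathbb F_p$-coefficients (SGA 4, XII and XIV). They give the following statements, with fibres taken over $k$-points.

**(H1)** If the fibres outside a closed $X'\subset X$ are acyclic, then $H^*(X,X')\cong H^*(Y,f^{-1}X')$.

**(H2)** If $Y'\subset Y$ is closed and $H^*(Y_x,Y'_x)=0$ for all $x$, then $H^*(Y,Y')=0$.

The next lemma is P. A. Smith's theorem, with its classical proof.

**Lemma 2.1.** *Let a group $\Gamma$ of order $p$ act on $X^n$ by permuting coordinates. Let $Y\subset X^n$ be closed, $\Gamma$-stable, finite-dimensional and acyclic. Then $Y^\Gamma$ is acyclic.*

*Proof.* Exhaust $Y$ by $\Gamma$-stable projective $Z$, with quotient maps $\pi:Z\to Z/\Gamma$. Let $\gamma$ generate $\Gamma$. Put
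$$\mathcal M=\pi_*\mathbb F_p,\qquad \mathcal M_+=(1-\gamma)\mathcal M,\qquad \mathcal M_-=(1-\gamma)^{p-1}\mathcal M .$$
The stalks of $\mathcal M$ are $\mathbb F_p[\Gamma]$ at free orbits and $\mathbb F_p$ at fixed points. Hence there are exact sequences
$$0\to\mathcal M_\mp\to\mathcal M\to\mathcal M_\pm\oplus(\mathbb F_p)_{Z^\Gamma}\to0,$$
compatible with restriction in $Z$.

Put $M^i_\pm=\varprojlim H^i(Z/\Gamma,\mathcal M_\pm)$. This vanishes for $i>2\dim Y$. For $i\ge1$, acyclicity gives $M^i_\pm\oplus H^i(Y^\Gamma)\cong M^{i+1}_\mp$. By descending induction, all these groups vanish. What remains is
$$0\to M^0_\mp\to\mathbb F_p\to M^0_\pm\oplus H^0(Y^\Gamma)\to0 .$$
So $\dim H^0(Y^\Gamma)\le1$. If $Y^\Gamma$ were empty, the constant section $1$ would lie in both $M^0_+$ and $M^0_-$, contradicting this sequence. ∎

## 3. Geometry of the reduction

Until §6.2, $G$ is semisimple and simply connected, so $\tilde W=W$. Let $\delta\in\mathrm{Aut}(W,S)$ be induced by $\sigma$.

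The perfect affine flag variety $\mathcal F=G(\breve F)/I$ is a space; in mixed characteristic this is [BS]. Its points are the chambers of the building, and its panels are projective lines. Write $\mathrm{pos}(c,c')\in W$ for relative position.

The automorphism $\Phi=b\sigma$ of $\mathcal F$ commutes with the $\sigma$-centralizer $J$ of $b$. It satisfies $\mathrm{pos}(\Phi c,\Phi c')=\delta\,\mathrm{pos}(c,c')\,\delta^{-1}$. For $C\subset W\delta$, put
$$X_C=X_C(\Phi)=\{c:\mathrm{pos}(c,\Phi c)\,\delta\in C\}.$$
This is closed if $C$ is an ideal. Write $X_x=X_{\{x\}}$ and $X_{<x}=X_{[x]\setminus\{x\}}$. For finite $C$, these schemes are finite-dimensional and locally perfectly of finite type.

We use the following results of He [He1, §§3–4]; see [HZ] for the setting of arbitrary $G$ and $F$.

**(K1)** Every $\sigma$-conjugacy class contains a lift of some $y\in W$ with $y\delta$ straight. Its Newton point is $\nu(y\delta)^+$.

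**(K2)** For straight $x_0$, the variety $X_{x_0}$ is nonempty if and only if $\nu(x_0)^+=\nu_b$. It is then discrete and a single $J$-orbit.

**(K3)** Let $ux_0$ be terminal, and consider a $K$-residue $gP_K/I$ meeting $X_{W_Kx_0}$. For each $u'\in W_K$, the residue meets $X_{u'x_0}$ in the classical Deligne–Lusztig variety of $u'$, for a Frobenius acting on $K$ through $x_0$. This is Lang's theorem for the reductive quotient of $P_K$.

In (K3), the variety of $u$ is irreducible by the support condition on $u$ [BR]. Its closure is the union of the varieties of the $u'\le u$.

For ideals $C,D\subset W$ and fixed chambers $c,c''$, put
$$E(C,D)=\{c':\mathrm{pos}(c,c')\in C,\ \mathrm{pos}(c',c'')\in D\}.$$
This is nonempty exactly when $\mathrm{pos}(c,c'')\in CD$.

**Lemma 3.1.** *If $D$ is principal or $C$ is gated, then $E(C,D)$ is empty or acyclic.*

*Proof.* First let $D=[y]$, and induct on $\ell(y)$. The case $y=1$ is trivial. On an $s$-panel, $\mathrm{pos}(c,\cdot)$ takes a value $z$ at one point and the value $zs>z$ elsewhere. So $E(C,[s])$ is empty, a point, or $\mathbb P^1$.

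For $y=y's>y'$, consider the space of chains $c,c_1,c_2,c''$ with successive positions in $C$, $[y']$, $[s]$. It maps onto $E(C[y'],[s])$ with fibres of the form $E(C,[y'])$. It also maps onto $E(C,[y])$ with fibres of the form $E([y'],[s])$. Apply (H1) twice.

Now let $C$ be gated, and put $m=\min(\mathrm{pos}(c,c'')^{-1}C)$. For every ideal $D$, the space $E(C,D)$ is nonempty if and only if $m^{-1}\in D$. Induct on $|D|$. A nonempty non-principal $D$ is a union of two smaller ideals $D_1,D_2$. If both contain $m^{-1}$, so does their intersection, and Mayer–Vietoris applies. Otherwise one $E(C,D_i)$ is empty and $E(C,D)$ equals the other. ∎

**Corollary 3.2.** *Let $C_1,\dots,C_n\subset W$ be gated, and fix $c_0,c_n$. The space of chains $c_0,\dots,c_n$ with $\mathrm{pos}(c_{i-1},c_i)\in C_i$ is acyclic if $\mathrm{pos}(c_0,c_n)\in C_1\cdots C_n$, and empty otherwise.*

*Proof.* Project to $c_1\in E(C_1,C_2\cdots C_n)$, and use induction and (H1). ∎

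For a rotation $x=sx'>x'$, $x''=x'*s$ in $W\delta$, put
$$Y=\{(c,c'):\mathrm{pos}(c,c')\le s,\ \mathrm{pos}(c',\Phi c)\,\delta\le x'\}.$$
The projections to $c$ and to $c'$ give maps
$$X_{[x]}\xleftarrow{\ f\ }Y\xrightarrow{\ f''\ }X_{[x'']}.\tag{4}$$
They are proper, surjective and $J$-equivariant. Their fibres are acyclic by Lemma 3.1.

**Proposition 3.3.** *The group $h^*(x)=H^*(X_{[x]},X_{<x})$ vanishes unless $\nu_{[x]}=\nu_b$.*

*Proof.* If $x$ is terminal and $\nu_{[x]}\ne\nu_b$, then $X_x=\emptyset$ by (K2) and (K3). So it suffices to show that vanishing of $h^*$ is invariant under rotations.

In (4), let $Y_1=\{c=c'\}$ and $Y_2=\{\mathrm{pos}(c',\Phi c)\delta<x'\}$. Then $f^{-1}X_{<x}=Y_1\cup Y_2$, so $h^*(x)=H^*(Y,Y_1\cup Y_2)$. If $x's>x'$, the same holds for $f''$, and $h^*(x)\cong h^*(x'')$.

Suppose $x's<x'$, so that $x''=x'$. Each fibre of $f''$ is then a whole panel. The subspace $Y_2$ either contains this panel or meets it in one point. By (H2), $H^*(Y,Y_2)=0$. Therefore
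$$h^i(x)\cong H^{i-1}(Y_1\cup Y_2,Y_2)=H^{i-1}(Y_1,Y_1\cap Y_2)=h^{i-1}(x').\qquad∎$$

**Corollary 3.4.** *If an ideal $C\subset W\delta$ contains every $x\in W\delta$ with $\nu_{[x]}=\nu_b$, then $X_C$ is acyclic.*

*Proof.* Let $C'\supset C$ be an ideal. Add the missing elements in order of length. Excision and Proposition 3.3 give $H^*(X_{C'})\cong H^*(X_C)$. Every projective subscheme of $\mathcal F$ lies in some $X_{C'}$, so $H^*(\mathcal F)\cong H^*(X_C)$.

Schubert varieties have the form $E(C_0,[y])$ with $C_0$ large, so they are acyclic. They form a directed exhaustion of $\mathcal F$, so $\mathcal F$ is acyclic. ∎

## 4. Acyclicity

**Theorem 4.1.** *Let $C\subset W\delta$ be gated, with slope $\nu_C\gg\nu_b$. If the order of $\epsilon(\delta)$ is a power of $p$, then $X_C$ is acyclic.*

*Proof.* For $n\ge1$, put
$$Y_n=\{(c_i)_{i\in\mathbb Z/n}\in\mathcal F^n:\ \mathrm{pos}(c_i,\Phi c_{i+1})\,\delta\in C\text{ for all }i\}.$$
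Equivalently, the chain $c_0,\Phi c_1,\dots,\Phi^{n-1}c_{n-1},\Phi^nc_0$ has successive positions in the gated ideals $\delta^iC\delta^{-i-1}$, for $0\le i<n$. The product of these ideals is $C^n\delta^{-n}$. By Corollary 3.2, the proper map
$$Y_n\to X_{C^n}(\Phi^n),\qquad (c_i)\mapsto c_0,$$
has acyclic fibres. The fibres have bounded dimension, so $Y_n$ is finite-dimensional.

The results of §3 apply to $\Phi^n$, on viewing $G$ over the unramified extension of degree $n$. The Newton point is then $n\nu_b$.

Let $n$ be a large power of $p$, so that $\epsilon(\delta^n)=1$. If $x\in W\delta^n$ and $\nu_{[x]}=n\nu_b$, Lemma 1.3(b) gives $\lambda(x)=n\nu_b+O(1)$. There is also $y_n\in C^n$ with $\lambda(y_n)=n\nu_C+O(1)$. Both bounds are independent of $n$ and $x$. Since $\nu_C\gg\nu_b$, for large $n$ all such $x$ satisfy
$$\lambda(x)+R\rho^\vee\le\lambda(y_n).$$
By Lemma 1.1(a), they all lie in $C^n$. So $X_{C^n}(\Phi^n)$ is acyclic by Corollary 3.4, and $Y_n$ is acyclic by (H1).

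Shifting indices by $n/p$ defines an action of $\mathbb Z/p$ on $Y_n$ with fixed locus $Y_{n/p}$. Repeated use of Lemma 2.1 shows that $Y_1=X_C$ is acyclic. ∎

## 5. Independence of the field

By (K1), we may assume $b$ lifts an element $y_0\in W$ with $\phi=y_0\delta$ straight. Identify $W$ with the set of chambers of the standard apartment. This set is $\Phi$-stable, and
$$\mathcal A_C:=W\cap X_C=\{z\in W:z^{-1}\phi z\in C\}.$$
We use the standard retraction from infinity along $\Phi$.

**Lemma 5.1.** *There is a map $\psi:\mathcal F(k)\to W$ that is the identity on $W$, commutes with $\Phi$, and satisfies $\mathrm{pos}(\psi c,\psi c')\le\mathrm{pos}(c,c')$. In particular $\psi(X_C)=\mathcal A_C$ for every ideal $C$.*

*Proof.* Let $a_n=\Phi^{-n}(1)\in W$. Let $\psi_n(c)=a_n\,\mathrm{pos}(a_n,c)$ be the retraction centred at $a_n$. It preserves types and adjacency, so it satisfies the inequality. Also $\Phi\psi_{n+1}=\psi_n\Phi$.

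Let $d$ be the gallery distance. The integers $d(a_n,c)-n\ell(\phi)$ are non-increasing. They are bounded below because $\phi$ is straight. So for large $n$, the chamber $a_n$ lies on a minimal gallery from $a_{n+1}$ to $c$, and $\psi_{n+1}(c)=\psi_n(c)$. Put $\psi=\lim\psi_n$. ∎

**Corollary 5.2.** *If $C$ has a slope and $X_C\neq\emptyset$, then $\nu_b\le\nu_C$. As $b$ varies, $\nu_{[x]}$ is the largest Newton point for which $X_{[x]}\ne\emptyset$.*

*Proof.* For $z\in\mathcal A_C$ we have $z^{-1}\phi^nz\in C^n$ and $\lambda(z^{-1}\phi^nz)=n\nu_b+O(1)$. This gives the inequality. For terminal $x$, equality is attained by (K2). Rotations preserve nonemptiness by (4). ∎

The relation between generic Newton points and Demazure powers is due to He [He2].

For $z,z'\in\mathcal A_C$, write $z\sim_Cz'$ if they lie in the same connected component of $X_C$. Call $z\in W$ a *straight chamber* if $z^{-1}\phi z$ is straight, and let $J_z$ be its stabilizer in $J$.

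A *potential* for $C$ is a function $\theta:W\to\mathbb R$ such that

- $\theta(\phi^{-1}zx)\le\theta(z)$ for all $z\in W$ and $x\in C$;
- $\theta(rz)=\theta(z)$ for every reflection $r\in W$ whose linear part fixes $\nu(\phi)$.

Potentials are needed only for Theorem A(2).

**Proposition 5.3.** *For every ideal $C\subset W\delta$:*

(a) *If $c,c'$ lie in one component of $X_C$, then $\psi c\sim_C\psi c'$.*

(b) *The relation $\sim_C$ depends only on $(W,S,\phi,C)$.*

(c) *Every $J$-orbit in $\pi_0(X_C)$ contains a component that meets $\mathcal A_C$ and is stable under $J_z$ for some straight chamber $z$.*

(d) *Every potential for $C$ is constant on $\sim_C$-classes.*

*Proof.* We induct on the largest length of an element of $C$. The empty ideal is trivial.

*Step 1: reduction to principal ideals.* Assume the statements for all $[x]$ with $x\in C$. Two points in one component of $X_C$ are joined by a chain in which consecutive points lie in one component of some $X_{[x]}$. Applying $\psi$ to this chain proves (a). It also shows that $\sim_C$ is generated by the relations $\sim_{[x]}$, which gives (b) and (d). Every component of $X_C$ contains a component of some $X_{[x]}$, which gives (c).

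*Step 2: rotations.* We show that the statements for $[x]$ and for $[x'']$ in (4) are equivalent. Both maps in (4) induce $J$-equivariant bijections on $\pi_0$. The map $\psi\times\psi$ retracts $Y$ onto
$$Y_W=\{(z,z')\in W^2: z'\in\{z,zs\},\ z'^{-1}\phi z\le x'\}.$$
Hence $Y_W$ surjects onto both $\mathcal A_{[x]}$ and $\mathcal A_{[x'']}$. Two points of $Y_W$ have equivalent first coordinates if and only if they have equivalent second coordinates. These facts transfer (a), (b) and (c) in both directions.

For (d), given a potential $\theta$ for $[x]$, put $\theta''(z)=\min(\theta(z),\theta(zs))$. Given instead a potential $\theta''$ for $[x'']$, put $\theta(z)=\max(\theta''(z),\theta''(zs))$. In both cases
$$\theta(\phi^{-1}z'y)\le\theta''(z')\le\theta(z)\qquad(z\in W,\ z'\in\{z,zs\},\ y\le x').$$
These inequalities show that $\theta$ and $\theta''$ are potentials for $[s][x']$ and $[x'][s]$ respectively. For $(z,z')\in Y_W$, taking $y=z'^{-1}\phi z$ gives $\theta(z)=\theta''(z')$. This transfers (d).

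*Step 3: terminal elements.* By Lemma 1.2, it remains to treat $C=[x]$ with $x=ux_0$ terminal. If $\nu(x_0)^+\ne\nu(\phi)^+$, then $X_{[x]}=X_{<x}$ and induction applies.

Suppose $\nu(x_0)^+=\nu(\phi)^+$. By Lemma 1.3(c) and Corollary 5.2, $X_{x'}$ is empty for every $x'\le x$ outside $W_Kx_0$. Thus
$$X_{[x]}=\bigcup_{u'\le u}X_{u'x_0},\qquad X_{[x_0]}=X_{x_0}.$$
By (K3), every nonempty intersection of $X_{[x]}$ with a $K$-residue is connected and meets $X_{x_0}$. The image of $X_{[x]}$ in $G(\breve F)/P_K$ is therefore the image of the closed discrete set $X_{x_0}$ under a proper map, so it is discrete. Hence these intersections are exactly the components. In particular $z\sim_Cz'$ if and only if $zW_K=z'W_K$.

This proves (b). It proves (a) because $\psi$ maps each $K$-residue into a coset of $W_K$. For (c), take $z\in\psi(X_{x_0})\subset X_{x_0}$ and use the transitivity in (K2).

For (d), let $z\in\mathcal A_C$. Then $z^{-1}\phi z\in W_Kx_0$, so $\phi$ normalizes the finite group $zW_Kz^{-1}$. The translation $\phi^N=t^{N\nu(\phi)}$ therefore preserves the fixed locus of this group. So the linear parts of its reflections fix $\nu(\phi)$, and every potential is constant on $zW_K$. ∎

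**Corollary 5.4.** *For every ideal $C$, the variety $X_C$ is connected if and only if $\mathcal A_C$ is a single $\sim_C$-class. Hence connectedness depends only on $(W,S,\phi,C)$, and not on $F$ or $G$.*

*Proof.* Necessity follows from Lemma 5.1. Conversely, suppose that $\mathcal A_C$ is nonempty and lies in one component $Z$. By Proposition 5.3(c), $J$ is transitive on $\pi_0(X_C)$, and $J_z$ stabilizes $Z$ for some straight chamber $z$. Let $N_T$ be the normalizer of the standard torus. Then $J\cap N_T(\breve F)$ preserves $\mathcal A_C$, so it also stabilizes $Z$.

These two subgroups generate $J$ (compare [N2, Lemma 1.3(4)]). Indeed, let $M$ be the Levi subgroup centralizing $\nu(\phi)$. Then $J$ is the group of $F$-points of the form of $M$ with Frobenius $\mathrm{Int}(b)\sigma$. By straightness, $z,\Phi z,\dots,\Phi^Nz=t^{N\nu(\phi)}z$ lie on a minimal gallery. So no wall parallel to $\nu(\phi)$ separates $z$ from $\Phi z$. The Iwahori subgroup $M(\breve F)\cap zIz^{-1}$ of $M(\breve F)$ is therefore Frobenius-stable, and the claim is the Iwahori–Bruhat decomposition of $J$.

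Thus $J$ stabilizes $Z$, and $Z=X_C$. ∎

## 6. Proof of the main theorems

### 6.1. Simply connected groups

**Theorem 6.1.** *Let $C\subset W\delta$ be a gated ideal with slope $\nu_C$.*

1. *If $\nu_C\gg\nu_b$, then $X_C$ is connected. If moreover $(*)$ holds, it is acyclic.*
2. *If $G_{\rm ad}$ is $F$-simple, $\nu_C\ne0$, and $\nu_C\gg\nu_b$ fails, then $X_C$ is empty or has infinitely many components.*

*Proof of (1).* By Lemma 1.4(b), the problem is a product over the $F$-simple factors. So assume that $\delta$ permutes the irreducible factors of $W$ cyclically. Write $\mathcal F=\prod_{i\in\mathbb Z/d}\mathcal F^{(i)}$ with $\Phi\mathcal F^{(i+1)}=\mathcal F^{(i)}$, and $C\delta^{-1}=\prod C^{(i)}$.

A point of $X_C$ is the same as a chain $c_0,\Phi c_1,\dots,\Phi^dc_0$ in $\mathcal F^{(0)}$ with successive positions in the gated ideals $\delta^iC^{(i)}\delta^{-i}$. Let $C'$ be the $0$-th factor of $C^d$. By Corollary 3.2 and (H1),
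$$H^*(X_C)\cong H^*\big(X_{C'}(\Phi^d|_{\mathcal F^{(0)}})\big).$$
The ideal $C'$ is gated. Its slope and the new Newton point are the $0$-th components of $d\nu_C$ and $d\nu_b$. Replacing $F$ by its unramified extension of degree $d$, we may therefore assume $W$ is irreducible.

Now $\epsilon(\delta)$ has order $e\in\{1,2,3\}$. If $e\in\{1,p\}$, which is condition $(*)$, Theorem 4.1 applies.

Otherwise put $F'=\mathbb F_e((t))$. Write $\delta=\tau'\epsilon(\delta)$, with $\tau'$ a length-zero element of the extended affine Weyl group of adjoint type. Take the unramified simply connected $F'$-group with root system $\Sigma$ and diagram automorphism $\epsilon(\delta)$. Let $G'$ be its inner twist by a lift of $\tau'$. It has the same $(W,S,\delta)$ as $G$.

Let $b'$ lift $y_0=\phi\delta^{-1}$ to $G'(\breve F')$. Since $F'$ has residue characteristic $e$, Theorem 4.1 shows that $X_C(b'\sigma)$ is connected. By Corollary 5.4, so is $X_C(b\sigma)$.

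*Proof of (2).* Assume $X_C\ne\emptyset$. Then $\beta=\nu_C-\nu_b\ge0$ by Corollary 5.2. Let $\alpha_i$ and $\varpi_i$ be the simple roots and fundamental weights. We claim there is an $i$ with
$$\varpi_i(\beta)=0,\qquad\alpha_i(\nu_b)>0 .$$
If $\beta=0$, this holds because $\nu_b\neq0$. If $\beta\ne0$, recall that $\beta$ is $\epsilon(\delta)$-invariant and that $\epsilon(\delta)$ is transitive on the components of the diagram. So some vertex $i$ with zero coefficient in $\beta$ is adjacent to one with positive coefficient. Then $\alpha_i(\beta)<0$, which proves the claim. Note that $\varpi_i(\nu_b)>0$.

Choose $u\in W_0$ with $\nu(\phi)=u\nu_b$, and put $\varpi=\varpi_i\circ u^{-1}$. Define
$$\theta(z)=\sup\{\varpi(\phi^{-n}zy\,v): n\ge0,\ y\in C^n\}.$$
This is finite. Indeed,
$$\phi^{-n}zyv=\phi^{-n}zv+\overline{\phi^{-n}z}\,(yv-v).$$
On the first term, $\varpi$ equals $-n\varpi_i(\nu_b)+O(1)$. The second term has dominant conjugate $\epsilon(\delta)^{-n}\lambda(y)$, so $\varpi$ is at most $n\varpi_i(\nu_C)+O(1)$ on it.

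By construction, $\theta(\phi^{-1}zx)\le\theta(z)$ for $x\in C$. The reflections whose linear parts fix $\nu(\phi)$ are permuted by conjugation by $\phi$. They preserve $\varpi$ because $\alpha_i(\nu_b)>0$. So $\theta$ is a potential.

For sufficiently divisible $N$, the translation $\phi^N\in W$ preserves the nonempty set $\mathcal A_C$, and $\theta(\phi^Nz)=\theta(z)+N\varpi_i(\nu_b)$. By Proposition 5.3(d), there are infinitely many components. ∎

### 6.2. Reductive groups

Let $G$ be arbitrary. Let $\tilde C\subset W\tau$ be either $\{w':w'\le w\}$ or $W_K\mathrm{Adm}(\mu)W_K$, and put
$$X=\{gI:g^{-1}b\sigma(g)\in I\tilde CI\}.$$
In the first case $X=X_{\le w}(b)$. In the second, $X\to X(\mu,b)_K$ is proper with fibres $P_K/I$. These are Schubert varieties, hence acyclic. So in both cases it suffices to study the fibres of $\eta:X\to\Omega(b,\tau)$.

Fix $\omega\in\Omega(b,\tau)$. After $\sigma$-conjugating $b$ by a lift of $\omega$, we may assume $\omega=1$ and $\eta(b)=\tau$. The kernel of $\eta$ is the product of the image of $G_{\rm sc}(\breve F)$ and $T(\breve F)\cap I$, where $T$ is the standard torus. So $b=b_1\dot\tau$ for some $b_1\in G_{\rm sc}(\breve F)$ and some lift $\dot\tau$ of $\tau$.

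Since $\dot\tau$ is basic, $\mathrm{Int}(\dot\tau)\sigma$ is the Frobenius of an inner form $H$ of $G_{\rm sc}$. It preserves the base alcove and induces $\delta=\tau\sigma$ on $(W,S)$, with $\epsilon(\delta)=\sigma_0$.

The neutral component of the perfect affine flag variety of $G$ is that of $H$ [HZ, §3]. Under this identification our fibre is $X_C$ for $(H,b_1)$, where $C$ is the image of $\tilde C\sigma$ in $\hat W$. The Newton point of $b_1$ is the image of $\nu_b$ in $V$.

By Lemma 1.4, $C$ is gated. In the first case, its slope is the image of $\nu_{b_w}$, by Corollary 5.2. In the second, it is the image of $\mu^\diamond$, by Lemma 1.4(c). Equality of Kottwitz invariants makes the central parts agree, so $\gg$ may be tested in $V$. Theorems A, B and C now follow from Theorem 6.1. ∎
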